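\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Crystallization in random geometric graphs]{Crystallization in random geometric graphs with too few edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

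\begin{abstract}
We study the random geometric graph on the unit torus, conditioned on having at most $t$ times its expected number of edges, where $t$ is a small constant. It had been predicted that this conditioning creates no structure. We show that the graph crystallizes once its mean degree exceeds a constant. In every dimension and norm, it is close to a disjoint union of equal cliques placed on a nearly optimal sphere packing. Our main theorem concerns a class of planar norms that contains the regular dodecagon and norms arbitrarily close to the Euclidean one. For these norms the cliques form a triangular lattice, which selects one of two orientations and keeps it over macroscopic distances, even if the mean degree stays bounded as the graph grows. The proof also shows that the Strauss point process in such a norm has a phase transition at every small interaction strength $\beta$, at an activity of order $1/\beta$.
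\end{abstract}
\maketitle

\section{Introduction}

A random geometric graph is obtained by scattering Poisson points of intensity $n$ on the unit torus and joining the pairs whose distance, in a fixed norm, is at most $r$. The model goes back to Gilbert \cite{Gilbert}, and its typical behavior is described in Penrose's monograph \cite{Penrose}. This paper asks what the graph looks like when its number of edges is far from typical.

For an excess of edges the answer is due to Chatterjee and Harel \cite{CH}: almost all extra edges lie in one giant clique. For a deficit of edges, they predicted Poisson-like statistics and no special combinatorial structure \cite[Section 2]{CH}. Lower tails of geometric functionals have since been treated by Hirsch, Jahnel and T\'obi\'as \cite{HJT} and by Hirsch and Willhalm \cite{HW}. At bounded mean degree, these works express the rate as a minimum of relative entropy over stationary point processes. They do not identify the minimizers, and so they leave the structure of the conditioned graph open.

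The difficulty is that this is a question about phase transitions in the continuum. Weighting the Poisson process by $e^{-\beta|E|}$, where $|E|$ is the number of edges, gives the Strauss process \cite{Strauss}, a basic repulsive model of spatial statistics. Physicists call it the penetrable sphere model. On the basis of simulations and approximate theories, they expect it to freeze into a crystal with many particles on each site \cite{LWL}. The rigorous theory has concerned uniqueness of the Gibbs measure at low activity \cite{MP,GJ}, and we know of no published proof that the Strauss process has a phase transition, in any norm.

Transitions are known for several other continuum models. These use several species \cite{Ruelle,GH}, many-body or saturated interactions \cite{LMP,DR}, interlocking non-convex particles \cite{BLRW}, or an interaction tied to a fixed grid \cite{HJLP}. More recent examples are hard disks in the hyperbolic plane \cite{BMP} and a specially constructed radial potential with algebraic decay \cite{OAI}.

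We show that the prediction of \cite{CH} fails, and that the conditioned graph is a crystal of cliques. That cliques appear is a fairly simple consequence of Tur\'an's theorem. Our main result is that, for a class of planar norms, the crystal has long-range orientational order at bounded mean degree. In that regime defects occur at positive density, and no large deviation principle can tell a single crystal from a mosaic of large grains.

The proof has two main ingredients. The first is a lower bound for the mean-field free energy which is sharp to high order. It comes from separating neighboring cliques by independent random walls. The second is a contour estimate for phases that have a continuum of ground states, as a crystal that can be translated does. The standard Pirogov--Sinai theory \cite{Zahradnik} does not cover such phases. We replace it by an argument that uses only Shearer's entropy inequality \cite{CGFS,MT} and a cheap way of gluing two crystals of the same orientation. Among the borrowed tools are the coarse-graining of Lebowitz and Penrose \cite{LP}, the random greedy independent set of Caro and Wei (see \cite{AS}), and Fejes T\'oth's proof of Thue's packing theorem \cite{FT}. Our wall inequality is a form of the variational inequality behind Vershik's limit shape for partitions \cite{Vershik}.

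\section{Definitions and Main Results}

Let $\omega$ be a Poisson process of intensity $n$ on the $d$-dimensional unit torus, and let $\|\cdot\|$ be a norm whose unit ball has volume $\nu$. Join $x,y\in\omega$ if $\|x-y\|\le r$. For small $r$, the number of edges $|E|$ has mean $\mu=\nu n^2r^d/2$. We write $|x|$ for the Euclidean norm, $D(x,R)$ for a Euclidean disk, and $|U|$ for the area of a region $U$.

Call a norm on $\mathbb{R}^2=\mathbb{C}$ \emph{dodecagonal} if
\begin{enumerate}
\item[(N1)] it is invariant under rotation by $\pi/2$;
\item[(N2)] $\|x\|\le|x|$, with equality exactly on the rays through the twelfth roots of unity;
\item[(N3)] $\|x\|=\ip xv$ in a neighborhood of each twelfth root of unity $v$.
\end{enumerate}
For every $\gamma>0$, the norm $\max\{|x|/(1+\gamma),\ \max_{v^{12}=1}\ip xv\}$ is an example. Its unit ball is a regular dodecagon for large $\gamma$, and tends to the Euclidean disk as $\gamma\to0$. By convexity, (N3) implies $\|x\|\ge\ip xv$ for all $x$. Hence $\|x\|\ge 0.96|x|$.

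Let $\LL^+$ be the triangular lattice generated by the sixth roots of unity, and let $\LL^-$ be its rotation by $\pi/2$. Both have area $a:=\sqrt3/2$ per point. For $\eps\le1/100$, a location $x$ is \emph{$(\eps,m,r)$-crystalline of type $\pm$} if there is a translate $\Lambda$ of $r\LL^\pm$ such that
\begin{itemize}
\item for each $y\in\Lambda\cap D(x,r/\eps)$, the disk $D(y,\eps r)$ contains between $(1-\eps)m$ and $(1+\eps)m$ vertices, and
\item at most $\eps m$ vertices of $D(x,r/\eps)$ are farther than $\eps r$ from $\Lambda$.
\end{itemize}
The vertices in each small disk form a clique, and the two types exclude each other. Our main result is the following.

\begin{theorem}\label{thm:main}
Fix a dodecagonal norm and $\eps\in(0,1/100]$. For every sufficiently small $t>0$ there is $\theta>0$ with the following property. Suppose that $r\le\theta$ and $nr^2\ge t^{-1/2}\log^{30}(1/t)$, and put $m_*=nr^2\sqrt{a\nu t}$. Then, for any two locations $x,y$ of the unit torus with $|x-y|\le\theta$,
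\[
\PP\big[x\text{ and }y\text{ are }(\eps,m_*,r)\text{-crystalline of the same type}\ \big|\ |E|\le t\mu\big]\ge1-\eps .
\]
\end{theorem}

By symmetry, each type has conditional probability close to $1/2$. The distance $\theta$ does not depend on $n$ or $r$. Thus, with $nr^2$ a fixed large constant, the choice of orientation is transmitted across a number of lattice spacings of order $\sqrt n$.

The \emph{Strauss process} with activity $\lambda$ and interaction strength $\beta$ is the Gibbs point process with pair potential $\beta\mathbf 1\{\|x-y\|\le1\}$; see \cite{Dereudre} for background. By Michelen and Perkins \cite{MP}, it has a unique Gibbs measure when $\lambda<e/(\nu\beta)$. This is the correct order of magnitude.

\begin{theorem}\label{thm:strauss}
For every dodecagonal norm there is a constant $C$ such that the Strauss process on $\mathbb{R}^2$ has two distinct translation-invariant ergodic Gibbs measures, related by a rotation by $\pi/2$, whenever
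\[
0<\beta\le1\qquad\text{and}\qquad C/\beta\le\lambda\le\exp(\beta^{-1/30}).
\]
\end{theorem}

Our last result is much more elementary, but it holds for every norm. Let $\Delta$ be the largest density of a packing of $\mathbb{R}^d$ by translates of the unit ball.

\begin{theorem}\label{thm:rate}
Fix $d\ge1$ and a norm. Suppose that $t\to0$, $r\to0$ and $m_*:=\nu nr^d\sqrt{t/(2^d\Delta)}\to\infty$. Then
\[
\log\PP[|E|\le t\mu]=-n+\big(\tfrac12+o(1)\big)\,n\sqrt{2^d\Delta t}\,\log(1/t).
\]
With conditional probability tending to one, adding and deleting $o(t\mu)$ edges turns the graph into a disjoint union of cliques, all but a vanishing fraction of which have $(1+o(1))m_*$ vertices. One can choose a vertex from each clique so that the balls of radius $r/2$ around these vertices form a packing of density $\Delta-o(1)$.
\end{theorem}

For the Euclidean norm itself we prove only Theorem \ref{thm:rate}. There the orientations form a continuum, our gluing argument does not apply, and long-range order remains open.

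\section{The Coarse-Grained Model}\label{sec:model}

Until Section \ref{sec:rate} the norm is dodecagonal. We describe the Strauss process by a large parameter $u$ and by the size $m$ of a clique. Set
\[
s=\frac2u,\qquad \alpha=as^2,\qquad \beta=\frac um,\qquad \lambda=\frac{me^u}{\alpha}.
\]
We work on a square torus $\T$ of side $L$, and always assume
\[
m\ge u^{30},\qquad L\ge u^4 .
\]
It is convenient to choose the unit of length so that the connection radius is $1+u^{-9}$. Let $\sS$ be the law with density proportional to $e^{-\beta|E|}$ with respect to the Poisson process of intensity $\lambda$ on $\T$. Relative entropy is denoted by $\KL$. Positive constants $C,c$ depend only on the norm unless stated otherwise, and $o(1)$ refers to $u\to\infty$, uniformly in $m$, $L$ and the configuration.

\begin{theorem}\label{thm:order}
Fix $\eps\in(0,1/100]$. Let $\sQ$ be a translation-invariant law of $\omega$ with $\mathcal K:=\KL(\sQ|\sS)/m\le u^{-6}L^2$. Then for all $x,y\in\T$,
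\[
\sQ\big[x\text{ and }y\text{ are }(\eps,m,1)\text{-crystalline of the same type}\big]\ge1-o(1)-C|x-y|\,\mathcal K/L^2 .
\]
Moreover, $|E|=(1+o(1))m^2L^2/(2a)$ with $\sS$-probability $1-o(1)$.
\end{theorem}

Divide $\T$ into $N^2$ square \emph{blocks} of side $\ell\in[u^{5/2},2u^{5/2}]$, and each block into square \emph{cells} with side in $[u^{-10},2u^{-10}]$. Put $\tau=u\ell$. The \emph{density} $\rho$ of a configuration is the function that is constant on each cell, with integral over the cell equal to $1/m$ times the number of points in it. We also regard $\rho$ as a measure, and call $\rho(U)$ the mass of $U$. Define $K\rho(x)=\rho\{y:\|y-x\|\le1\}$ and
\begin{equation}\label{eq:E}
\cE=\rho\big(\log(\alpha\rho)-1\big)+\frac u2\,\rho\,(K\rho-2)+p,
\end{equation}
where
\[
p_0=\frac1{as(1+s)},\qquad p=p_0+\frac{\pi^2}{2au}+u^{-7/4}.
\]
The function $\cE$ is the mean-field free energy per unit area, in units of $m$. The constant $p$ is chosen so that the best crystal has free energy very close to zero.

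Fix $r_0<1/100$ such that (N3) holds on $D(v,10r_0)$, and then a constant $\eta>0$ much smaller than $r_0$. A point $x$ is \emph{ordered of type $\pm$} if each disk $D(x+v,\eta)$ with $v\in\LL^\pm$ and $|v|\le5$ has mass within $\eta$ of $1$, and the rest of $D(x,5)$ has mass at most $\eta$. If $x$ and $x'$ are ordered and $|x-x'|\le3$, then each of the seven central disks for $x'$ meets one of the disks for $x$. So the two types agree, and $x'-x$ is within $2\eta$ of a lattice vector.

The \emph{defect set} $\cD$ consists of the points that have no ordered point within distance $3/4$. Every other point inherits a \emph{type} from a nearby ordered point. The type is constant along any path that avoids $\cD$. A block has \emph{label} $\pm$ if more than half of its area has type $\pm$, and otherwise it has no label.

\section{Outline of the Proof}

The optimal density has unit masses on a triangular lattice of spacing $1+s$, each spread over a small hexagon of area $\alpha$. A boundary between the two types costs at least $cu$ per unit length, or $c\tau$ per block. We need to show that two crystals of the \emph{same} type can be joined for much less than this.

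Leaving a crack between them costs order $u$ per unit length, which is too much. Instead we insert a strip of width $\kappa u$, for a large constant $\kappa$, and fill it with a slightly deformed lattice that absorbs their relative translation. This works only if the lattice vectors of the two crystals agree to within $o(1/u)$. A rotation by an angle of order $1/u$ costs only order $1/u$ per site, so the free energy must be known to within $o(1/u)$. This explains the term $\pi^2/(2au)$ in $p$. Section \ref{sec:functional} proves the required lower bound and carries out the gluing.

Section \ref{sec:contour} turns these deterministic facts into a contour estimate. Condition on a family of contours, and consider the region on the $+$ side of it. We complete this region to a configuration on the whole torus, using an independent sample that is mostly of type $+$. Shearer's inequality shows that the added part carries at most its share of the total free energy. The completed law cannot beat the Gibbs measure, so the $+$ region carries at least its share. The same holds for the $-$ region. Hence nothing compensates for the cost of the contours. This argument needs a sample that is mostly of one type, which is what we want to prove. We break the circle by adding a ferromagnetic coupling and lowering it continuously from infinity to zero.

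Section \ref{sec:transfer} passes from the Strauss process to the conditioned graph, and Section \ref{sec:rate} proves Theorem \ref{thm:rate}.

\section{Analysis of the Free Energy Functional}\label{sec:functional}

The first four subsections prove the following proposition.

\begin{pro}\label{pro:excess}
For large $u$, one can assign to each density $\rho$ a function $g\ge0$ on $\T$, its \emph{excess}, with the following properties.
\begin{enumerate}
\item[(i)] We have $g\ge u$ within distance $1$ of $\cD$. For all $x$,
\[
\int_{D(x,1)}\big(|\cE|+u\rho+u\rho K\rho\big)\le C(u+g(x)).
\]
\item[(ii)] Let $\chi:\T\to[0,1]$ satisfy $|\nabla^k\chi|\le C\ell^{-k}$ for $k\le3$, and let $\Omega$ be the $\ell$-neighborhood of the support of $\nabla\chi$. Then
\[
\int\chi\,\cE\ge c\int\chi g-\frac C\ell\int_\Omega\big(u^{2/3}+u^{1/3}g\big).
\]
\item[(iii)] Let $\cR$ be a rectangle with sides at least $10$ and area $O(u)$. Suppose that the integral of $g$ over its $10$-neighborhood is at most $u^{-1/4}$. Then all points of $\cR$ have the same type $\pm$, and there are disks of radius $o(1)$, centered on a translate of $(1+s)\LL^\pm$, as follows. Each disk centered in $\cR$ has mass $1+o(1)$. The mass of $\cR$ outside the disks is $o(|\cR|)$. The pairs $(x,y)$ with $x\in\cR$ and $\|x-y\|\le1+2u^{-9}$ that do not lie in a common disk have $\rho\otimes\rho$-measure $o(|\cR|)$.
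\end{enumerate}
\end{pro}

\subsection{Geometric Lemmas}
For a function $\phi\in C^3(\T)$, let $[\phi]_k(x)$ be the supremum over $D(x,10)$ of its derivatives of orders $k,\dots,3$, in absolute value. A \emph{standard hexagon} is a regular hexagon of inradius $1/2$; its area is $a$.

\begin{lem}\label{lem:quad}
Let $V_y\subset D(y,1)$ be finitely many essentially disjoint sets, let $O$ be the part of $\T$ they leave uncovered, and let $H_y$ be a standard hexagon centered at $y$. Then
\[
\Big|\int\phi-\sum_y|V_y|\phi(y)-\int_O\phi\Big|\le C\sum_y\big([\phi]_1|V_y\triangle H_y|+[\phi]_3\big)+C\int_O[\phi]_1 .
\]
In the term indexed by $y$, the brackets may be evaluated at any point of $D(y,2)$.
\end{lem}
\begin{proof}
A regular hexagon has isotropic second moments. So there is an absolute constant $\gamma$ such that $\tilde\phi=\phi-\gamma(\partial_1^2+\partial_2^2)\phi$ satisfies $\int_{H_y}(\tilde\phi-\phi(y))=O([\phi]_3)$. Now use $\int\phi=\int\tilde\phi$, and split the last integral over the $V_y$ and $O$.
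\end{proof}

The next lemma is a stable form of Fejes T\'oth's inequality \cite{FT}.

\begin{lem}\label{lem:thue}
Let $\Pi$ be a set with Euclidean distances at least $1$. For $y\in\Pi$, let $V_y$ be the intersection of the Voronoi cell of $y$ with $D(y,1/\sqrt3)$. Then $|V_y\triangle H_y|\le C(|V_y|-a)$ for some standard hexagon $H_y$ centered at $y$.
\end{lem}
\begin{proof}
Each neighbor at distance $\varrho<2/\sqrt3$ cuts a cap of area $A(\varrho)$ from the disk. We have $\pi/3-6A(1)=a$ and $A(1)-A(\varrho)\ge c(\varrho-1)$. Two such neighbors subtend an angle above $51.3^\circ$ at $y$, and above $52.5^\circ$ if one of them is within distance $1.1$. So there are at most seven. If there are seven, all are farther than $1.1$, and $7A(1.1)<2A(1)$. Thus $|V_y|-a\ge c$ unless there are exactly six. In that case $|V_y|-a\ge c\sum_j(\varrho_j-1)$. The six angles add up to $2\pi$ and each is at least $\pi/3-C\sum_j(\varrho_j-1)$, which gives the claim.
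\end{proof}

\subsection{A Leading-Order Bound}
Take a Poisson process of intensity $\rho(x)\,dx\,dt$ on $\T\times(0,\infty)$. Keep a point if no earlier point lies within $\|\cdot\|$-distance $1$ of it, and let $\Pi\subset\T$ be the set of kept locations. Then $\Pi$ has intensity $\rho/K\rho$, and by (N2) its Euclidean distances exceed $1$. With $V_y$ as in Lemma \ref{lem:thue} and $O$ the uncovered set, define a nonnegative measure and a function by
\[
\cX=\frac{\rho\,(K\rho-1)^2}{K\rho}\,dx+\frac1a\,\E\Big[\sum_{y\in\Pi}(|V_y|-a)\delta_y+\mathbf 1_O\,dx\Big],\qquad g_0(x)=u\,\cX(D(x,1)).
\]

\begin{lem}\label{lem:coarse}
We have $g_0\le Cu$ outside $\cD$, and the inequality in Proposition \ref{pro:excess}(i) holds with $g_0$ in place of $g$. For nonnegative $\phi\in C^3(\T)$,
\begin{equation}\label{eq:coarse}
\int\phi\,\cE\ge\int\phi\,(cg_0-C\log u)-C\int\big([\phi]_1(g_0+\log u)+u[\phi]_3\big).
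\end{equation}
Finally, there is a constant $R_1$ such that $\int_{D(x,R_1)}g_0\ge cu$ for every $x\in\cD$.
\end{lem}
\begin{proof}
Near a point outside $\cD$ the mass is bounded, which gives the first claim. Next,
\[
\rho(1+K\rho)\le C\frac{\rho}{K\rho}\big(1+(K\rho-1)^2\big),
\]
and $\rho/K\rho$ has bounded integral over unit disks because it is the intensity of $\Pi$. Since $\rho$ is constant on cells, $\rho\le u^{20}K\rho$. These facts give the second claim.

For \eqref{eq:coarse}, note that $p=u/(2a)+O(1)$ and $\rho(\log(\alpha\rho)-1)\ge-1-C\rho\log u$. Therefore
\[
\cE\ge\frac u2\Big[\frac{\rho(K\rho-1)^2}{K\rho}+\frac1a-\frac\rho{K\rho}\Big]-C(1+\rho)\log u .
\]
We have $\int\phi\rho/K\rho=\E\sum_{y\in\Pi}\phi(y)$. By Lemmas \ref{lem:quad} and \ref{lem:thue}, the integral of the bracket against $\phi$ differs from $\int\phi\,d\cX$ by at most $C\int([\phi]_1g_0/u+[\phi]_3)$. Averaging over unit disks, and using the second claim for the last term, gives \eqref{eq:coarse}.

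If the last claim fails, there are densities $\rho_k$, on tori of diverging size, with $0\in\cD$ and $\cX(D(0,k))\to0$. Along a subsequence the sets $\Pi$ converge locally in law. In the limit, the sets $V_y$ are standard hexagons that cover the plane, so the limit is a triangular lattice of spacing $1$. Its distances in $\|\cdot\|$ are at least $1$, so by (N2) it is a translate of $\LL^+$ or $\LL^-$.

The restrictions of $\Pi$ to two distant disks of radius $3$ are independent, and in the limit each of them determines the lattice. Hence the lattice is deterministic, and $\rho_k/K\rho_k$ converges vaguely to its counting measure. By the Cauchy--Schwarz inequality and the first term of $\cX$, we have $\rho_k-\rho_k/K\rho_k\to0$ in $L^1_{\rm loc}$. So the lattice point nearest to $0$ is ordered for large $k$. This contradicts $0\in\cD$.
\end{proof}

\subsection{Random Walls}
Choose a maximal $1/2$-separated set of ordered points $x_i$, called \emph{sites}. In this subsection we work at distance more than $5$ from $\cD$. There, each site $x_i$ has six neighbors $x_j$, with $|x_j-x_i-v_{ij}|\le2\eta$, where the $v_{ij}$ are the unit vectors of the lattice of its type. Let $\rho_i$ be the restriction of $\rho$ to $D_i=D(x_i,r_0)$, and let $M_i$ be its mass, so that $|M_i-1|\le2\eta$. Put $\rho_*=\rho-\sum_i\rho_i$.

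Fix neighbors $i,j$, write $v=v_{ij}$, and define in local coordinates
\[
A(t)=\rho_i\{x:\ip xv+\tfrac12>t\},\qquad B(t)=\rho_j\{x:\ip xv-\tfrac12<t\},\qquad Y=B-A .
\]
The function $Y$ is continuous and nondecreasing. By (N3), $\int\rho_iK\rho_j=\int A\,dB$. Let $\zeta(z)=1/(1+e^{-z})$. The \emph{wall} $W=W_{ij}$ is a random variable in $[-\infty,\infty]$ with $\PP[W\le t]=\zeta(uY(t))$. Note that $W_{ji}$ has the law of $-W_{ij}$. Put
\[
V_{ij}(x)=-\log\PP\big[W>\ip xv+\tfrac12\big]=\log\big(1+e^{uY(\ip xv+1/2)}\big).
\]

\begin{lem}\label{lem:wall}
We have $\displaystyle u\int\rho_iK\rho_j\ge\int V_{ij}\rho_i+\int V_{ji}\rho_j-\frac{\pi^2}{6u}$.
\end{lem}
\begin{proof}
Since $\log(1+e^z)=z^++\log(1+e^{-|z|})$, the two integrals on the right add up to
\[
u\int Y^+\,(-dA)+u\int Y^-\,dB+\int\log(1+e^{-u|Y|})\,dY .
\]
The last term is at most $\pi^2/(6u)$. Choose $t_0$ with $A(t_0)=B(t_0)=b$. Integration by parts gives $\int Y^+(-dA)=\int_{t_0}^\infty A\,dB+b^2/2$, while $\int Y^-dB=\int_{-\infty}^{t_0}A\,dB-b^2/2$.
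\end{proof}

Choose $w_{ij}=-w_{ji}$ so that $W_{ij}-w_{ij}$, truncated to the interval $[-s/20,s/20]$, has mean zero. Since the sites are ordered, $w_{ij}$ is within $4\eta$ of $\ip{x_i}{v_{ij}}+1/2$. The \emph{tiles}
\[
T_i=\{x:\ip x{v_{ij}}\le w_{ij}\text{ for all six }j\}
\]
are hexagons with disjoint interiors. From now on $O$ denotes the set they leave uncovered.

For a fixed site $i$, list the six directions cyclically as $v_1,\dots,v_6$. Choose the center $z_i$ so that the numbers $h_k=h_{ij}:=w_{ij}-\ip{z_i}{v_{ij}}-1/2$ satisfy $\sum_kh_kv_k=0$. Then $|z_i-x_i|$ and $|h_k|$ are at most an absolute constant times $\eta$. Let $C(h)=\{x:\ip x{v_k}\le h_k\text{ for all }k\}$ and $C_i=z_i+C(h)$. If all six lines touch $C(h)$, its area is
\begin{equation}\label{eq:Q}
Q(h)=\frac1{\sqrt3}\sum_k(2h_kh_{k+1}-h_k^2).
\end{equation}
Write the mean of the $h_k$ as $\bar h=s\xi/2$. Diagonalizing \eqref{eq:Q} by the discrete Fourier transform gives
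\begin{equation}\label{eq:areas}
Q(h)=\alpha\xi^2-q,\qquad |T_i|=a(1+s\xi)^2-q,\qquad\text{where } 0\le q\asymp\sum_k(h_k-\bar h)^2 .
\end{equation}
Even if some lines do not touch $C(h)$, we have $|C(h)|\le\alpha\xi^2$, as one sees by moving those lines inward. For $\xi>0$, equality requires that all $h_k$ are equal.

Put $\cV_i=\sum_j\int V_{ij}\rho_i$, and define the free energy of the site by
\[
\Phi_i=\int\rho_i\big(\log(\alpha\rho_i)-1\big)+\cV_i+\frac u2(M_i^2-2M_i)+p_0|T_i| .
\]

\begin{lem}\label{lem:site}
The following hold.
\begin{enumerate}
\item[(a)] $|\Phi_i|\le Cu$, and $\cV_i+u\max_k|h_k|+u\big(\int|x-z_i|\rho_i\big)^2\le C(1+\Phi_i^+)$.
\item[(b)] For each $\eps'>0$ there is $\delta'>0$ such that, for large $u$, we always have $\Phi_i\ge-\eps'$, and $\Phi_i\le\delta'$ implies $\max_k|h_k/s-1/2|+\|\rho_i-\alpha^{-1}\mathbf 1_{C_i}\|_{L^1}\le\eps'$.
\item[(c)] There is $c_1>0$ such that $\Phi_i\ge-e^{-cu}$ whenever all six neighbors have $\Phi_j\le c_1$.
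\end{enumerate}
\end{lem}
\begin{proof}
We drop the index $i$ from $\Phi$, $\cV$ and $M$. The bound $|\Phi|\le Cu$ follows from $\rho_i\le2u^{20}$. Since $p_0a(1+s)^2=1+u/2$, we have $p_0a(1+s\xi)^2\ge1+u/2+2(\xi-1)$. Hence
\begin{equation}\label{eq:Phi}
\Phi\ge\int\rho_i\log(\alpha\rho_i)+\cV+1-M+\frac u2(M-1)^2+2(\xi-1)-p_0q .
\end{equation}

Let $C'=z_i+C(h+s^2)$, and let $b$ be the mass of $\rho_i$ outside $C'$. For one wall, choose $t_1$ with $Y(t_1)=-u^{-2/3}$. Then $\PP[W\le t_1]\le\exp(-u^{1/3})$, and so $w_{ij}\ge t_1-s^2$. For $t>t_1$ we have $Y(t)\ge A(t_1)-A(t)-u^{-2/3}$. Thus $\int V_{ij}\rho_i\ge\frac u2\big((A(t_1)-u^{-2/3})^+\big)^2$. Summing over the six walls gives
\begin{equation}\label{eq:b}
\cV\ge ub^2/24-o(1).
\end{equation}
If $b\ge1/2$ and $\eta$ is small, then \eqref{eq:Phi} gives $\Phi\ge cu$, and (a) and (b) are trivial.

Otherwise $C'$ contains a point $z$. Put $\xi'=\xi+2s$. The six numbers $h_k+s^2-\ip{z-z_i}{v_k}$ are nonnegative and have sum $3s\xi'$, and $(h_k-\bar h)_k$ is an orthogonal projection of this vector. So $|h_k-\bar h|\le3s\xi'$ and $p_0q\le Cs\xi'^2\le\xi'$, the last step because $s\xi'=O(\eta)$.

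Let $M'=M-b$. Let $\mathcal H\ge0$ be $M'$ times the relative entropy of the normalized restriction of $\rho_i$ to $C'$, with respect to the uniform law on $C'$. By Jensen's inequality, the mass outside $C'$ contributes at least $b\log(\alpha b)$ to the integral in \eqref{eq:Phi}. By \eqref{eq:b}, $b\log(\alpha b)+\cV/2\ge-o(1)$. Therefore
\[
\Phi\ge\mathcal H+M'\log\frac{\alpha M'}{|C'|}+2(\xi'-1)-Cs\xi'^2+\frac\cV2+\frac u4(M-1)^2-o(1).
\]
As $|C'|\le\alpha\xi'^2$, this gives $\xi'+\cV+ub^2+u(M-1)^2\le C(1+\Phi^+)$. Part (a) follows, because $\int|x-z_i|\rho_i\le b+C(\max_k|h_k|+s^2)$.

Along any sequence with $u\to\infty$ and $\Phi$ bounded above, we get $M'\to1$, and $\xi'$ and $|C'|/\alpha$ stay bounded away from $0$ and $\infty$. So
\[
\Phi\ge\mathcal H+\log\frac{\alpha\xi'^2}{|C'|}+2(\xi'-1-\log\xi')-o(1).
\]
The three terms are nonnegative. If they tend to $0$, then $\xi'\to1$, and $h_k/s\to1/2$ by the equality case after \eqref{eq:areas}. Pinsker's inequality now gives (b).

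For (c) we may assume that $\Phi\le c_1$ as well. The choice of $w=w_{ij}$ forces $\PP[W\le w-s/40]\le2/3$, that is, $uY(w-s/40)\le\log2$. If $c_1$ is small, (b) gives $A(w-s/20)-A(w-s/40)\ge c$. Hence $\PP[W\le w-s/20]\le e^{-cu}$. The same argument at the site $j$ bounds the other tail.

Now take the six walls to be \emph{independent}. Then $\int_{D_i}\exp(-\sum_jV_{ij})$ is the expected area of the part of $D_i$ where $\ip x{v_{ij}}+1/2<W_{ij}$ for all $j$. Truncating the walls changes this by at most $e^{-cu}$. After truncation, the region is $z_i+C(\tilde h)$, where the $\tilde h_k\in[0.4s,0.6s]$ are independent with means $h_k$. All six lines touch it, and $\E Q(\tilde h)\le Q(h)$ by \eqref{eq:Q}. Put $\Lambda=\log(Q(h)/\alpha)$. Jensen's inequality gives
\[
\int\rho_i\log(\alpha\rho_i)+\cV\ge M\log M-M\Lambda-e^{-cu}.
\]
Insert this in \eqref{eq:Phi}, use $M\log M+1-M\ge0$, and minimize over $M$:
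\[
\Phi\ge2(\xi-1)-\Lambda-\frac{\Lambda^2}{2u}-p_0q-e^{-cu}.
\]
Here $\Lambda=\log(\xi^2-q/\alpha)$. With $X=(\xi-1)^2+q/\alpha$, we have $2(\xi-1)-\Lambda\ge cX$, while the next two terms are $O(X/u)$. This proves (c).
\end{proof}

For $x$ at distance more than $10$ from $\cD$, define
\[
g_1(x)=\sum_{x_i\in D(x,1)}\Phi_i^++u\rho_*(D(x,1))+u\,|O\cap D(x,1)|.
\]
Note that $g_1\le Cu$.

\begin{lem}\label{lem:fine}
If $\phi\in C^3(\T)$ is nonnegative and vanishes within distance $30$ of $\cD$, then
\[
\int\phi\,\cE\ge c\int\phi g_1-C\int\Big([\phi]_1\sqrt{u(1+g_1)}+u[\phi]_3\Big).
\]
\end{lem}
\begin{proof}
Call an error \emph{acceptable} if it is bounded by the last term. Since $g_1\le Cu$, errors of order $\int[\phi]_1(1+g_1)$ are acceptable.

A point outside the disks $D_i$ is within Euclidean distance $1-r_0/4$ of all three vertices of the lattice triangle that contains it. So $K\rho\ge3-3\eta$ there, and $\cE-p\ge u\rho_*/4-e^{-cu}$. On $D_i$ we have
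\[
\cE-p\ge\rho_i\Big(\log(\alpha\rho_i)-1+\frac u2(M_i-2)+\frac u2\sum_jK\rho_j\Big),
\]
where the sum is over the six neighbors. The right side is $O(1+u\rho_i)$. By Lemma \ref{lem:site}(a), replacing $\phi$ by $\phi_i:=\phi(z_i)$ on $D_i$ causes an acceptable error.

The pair $i,j$ now contributes $\frac12(\phi_i+\phi_j)u\int\rho_iK\rho_j$. Apply Lemma \ref{lem:wall}, and change the weight of $\int V_{ij}\rho_i$ to $\phi_i$. Also apply Lemma \ref{lem:quad} to the tiles, which differ from standard hexagons by area $O(\max_k|h_k|)$. By Lemma \ref{lem:site}(a), both steps cause acceptable errors. With $p'=p-e^{-cu}$, we are left with
\[
\sum_i\phi_i\Big(\Phi_i-\frac{\pi^2}{2u}+(p'-p_0)|T_i|\Big)+\frac u4\int\phi\rho_*+p'\int_O\phi .
\]
Since $|T_i|\ge a-C(1+\Phi_i^+)/u$, the expression in parentheses is at least $\Phi_i-o(1)\Phi_i^++u^{-7/4}/2$. By parts (b) and (c) of Lemma \ref{lem:site}, $\Phi_i^-\le e^{-cu}+o(1)\sum_j\Phi_j^+$. So the sum is at least $\frac12\sum_i\phi_i\Phi_i^+$, up to an acceptable error. Averaging over unit disks finishes the proof.
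\end{proof}

\subsection{Combining the Two Bounds}
\begin{proof}[Proof of Proposition \ref{pro:excess}]
Let $R\ge100+4R_1$ be a large constant, and let $\cD^*$ be the $3R^2$-neighborhood of $\cD$. Set $g=u+g_0$ on $\cD^*$ and $g=g_1$ elsewhere. Part (i) follows from Lemma \ref{lem:coarse}.

For (ii) we use a logarithmic cutoff. Let $\vartheta$ be a mollification, at radius $R/4$, of
\[
\frac\pi2\min\Big\{1,\frac{\log^+(\operatorname{dist}(x,\cD)/R)}{\log R}\Big\}.
\]
Then $[\vartheta]_1$ vanishes unless $R/2\le\operatorname{dist}(x,\cD)\le2R^2$, and $[\vartheta]_k\le CR^{1-k}/(\operatorname{dist}(x,\cD)\log R)$. Let $\cD'$ be a maximal $1$-separated subset of $\cD$. The integral of $[\vartheta]_1^2+[\vartheta]_3$ over the points whose nearest element of $\cD'$ is a given $y$ is at most $C/\log R$. Until $R$ is fixed, constants do not depend on it.

Apply \eqref{eq:coarse} to $\phi_0=\chi\cos^2\vartheta$ and Lemma \ref{lem:fine} to $\phi_1=\chi\sin^2\vartheta$, and add. The error terms that involve a derivative of $\chi$ total at most $C\ell^{-1}\int_\Omega(g+\sqrt{u(1+g)})$, which is allowed in (ii). So is the error from replacing $\chi(x)$ by $\chi(y)$ when $y\in\cD'$ and $|x-y|\le4R^2$. We ignore such terms.

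For $\psi=\sin^2\vartheta$ or $\cos^2\vartheta$, we have
\[
[\psi]_1\le C\big(\sqrt\psi\,[\vartheta]_1+[\vartheta]_1^2\big),\qquad[\psi]_3\le C\big([\vartheta]_3+[\vartheta]_1^2\big).
\]
On the support of $[\vartheta]_1$, both $g_0$ and $g_1$ are at most $Cu$. So for $k=0,1$ the remaining first-derivative error is at most $C\int\chi[\psi]_1\sqrt{u(g_k+\log u)}$. By the arithmetic--geometric mean inequality, this is at most $\frac c2\int\phi_kg_k+C\int_{\cD^*}\chi\log u+Cu\int\chi[\vartheta]_1^2$. Altogether,
\[
\int\chi\,\cE\ge\frac c2\int(\phi_0g_0+\phi_1g_1)-C\Big(\frac u{\log R}+R^4\log u\Big)\sum_{y\in\cD'}\chi(y).
\]
By the last claim of Lemma \ref{lem:coarse}, $\int\phi_0g_0\ge c'u\sum_{y\in\cD'}\chi(y)$. Fix $R$ large and then take $u$ large, so that the negative term is absorbed. Finally, $g\le Cu$ on the part of $\cD^*$ where $\vartheta\ne0$. Hence $\int\chi g\le\int(\phi_0g_0+\phi_1g_1)+CR^4u\sum_{y\in\cD'}\chi(y)$, and (ii) follows.

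For (iii), the hypothesis implies that the $9$-neighborhood of $\cR$ avoids $\cD^*$. So the type is constant there, and $g=g_1$. Near $\cR$ we have $\Phi_i\le Cu^{-1/4}$ at all sites, and both the mass of $\rho_*$ and the area of $O$ are $O(u^{-5/4})$. By Lemma \ref{lem:site}(b), $h_{ij}=s/2+o(s)$ and $\rho_i$ is within $o(1)$ of $\alpha^{-1}\mathbf 1_{C_i}$ in $L^1$. Neighboring hexagons $C_i,C_j$ are separated by a strip of width $1$ normal to $v_{ij}$. So all the claims follow once we show that the $z_i$ are within $o(1)$ of one translate of $(1+s)\LL^\pm$.

Put $d_{ij}=z_j-z_i-(1+s)v_{ij}$. Then $\ip{d_{ij}}{v_{ij}}=h_{ij}+h_{ji}-s=o(s)$. For three mutually neighboring sites, the three lines between their tiles enclose an uncovered equilateral triangle of height $|\Theta|$, where
\[
\Theta=w_{ij}+w_{jk}+w_{ki}=\sum_{\rm cyclic}\Big\langle\frac{z_i+z_j}2,v_{ij}\Big\rangle+o(s).
\]
Consider the affine displacement that takes an ideal triangle of side $1+s$ to $z_iz_jz_k$. The three numbers $\ip{d_{ij}}{v_{ij}}$ determine the symmetric part of its gradient, and the cyclic sum is a nonzero multiple of its curl. Hence $|d_{ij}|\le C|\Theta|+o(s)$. There are $O(u)$ triangles, and $\sum\Theta^2=O(u^{-5/4})$. By the Cauchy--Schwarz inequality, $\sum|d_{ij}|\le O(u^{-1/8})+o(1)$, as required.
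\end{proof}

\subsection{Planting and Gluing Crystals}
For a function $\varrho\ge0$ supported on a region $Z$, define
\[
\mathcal F(\varrho,Z)=\int\varrho\big(\log(\alpha\varrho)-1-u\big)+\frac u2\iint_{\|x-y\|\le1+u^{-9}}\varrho(x)\varrho(y)+p|Z| .
\]
This will be the free energy of a Poisson process of intensity $m\varrho$ on $Z$. We first show that the constant $p$ is sharp.

\begin{lem}\label{lem:trial}
There is a probability density $f$ on $D(0,s)$ such that the sum $\varrho$ of its translates by the points of $(1+s+u^{-9})\LL^+\cap[2,L-2]^2$ satisfies $\mathcal F(\varrho,\T)\le Cu^{-7/4}L^2=o(\tau N^2)$.
\end{lem}
\begin{proof}
Let $f$ be proportional to $\prod_k\zeta(y_k)$ on $D(0,s)$, where $y_k=(u^2/3)(s/2-\ip x{v_k})$. This product is within $u^{-100}$ of the indicator of a hexagon of area $\alpha$, except in a layer of width $u^{-2}\log^2u$ around its boundary. Away from the corners only one factor matters, and along a side the measure $dx/\alpha$ projects to $dy_k/u$. The corners contribute $O(u^{-2}\log^4u)$ to each quantity below. Up to this error, the product has integral $1$ against $dx/\alpha$, and
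\[
\int f\log(\alpha f)=\frac6u\int\zeta\log\zeta=-\frac{\pi^2}u .
\]
Up to the same error, each pair of neighbors contributes $u^{-1}\iint_{y+y'\le0}\zeta(y)\zeta(y')=\pi^2/(6u)$. There are three pairs per site, so the total per site is
\[
-1-\frac u2-\frac{\pi^2}{2u}+pa(1+s)^2+O(u^{-2}\log^4u)=O(u^{-7/4}).
\]
The empty margin costs $O(uL)$.
\end{proof}

Let $\delta>0$ be a small constant, to be fixed in Section \ref{sec:contour}. Until then, $C$ and $c$ do not depend on $\delta$. Distances between blocks are $\ell^\infty$ distances, counted in blocks. For a block $z$, let $\hat z$ be the $3\times3$ square of blocks around it, and let $G_z=\int_{\hat z}g$. Call $z$ \emph{clean} if $G_z\le\delta\tau$.

\begin{lem}\label{lem:clean}
If $z$ is clean, then all of $\hat z$ has one type, apart from a set of area at most $(G_z/\tau)^2\ell^2$. In particular, its nine blocks have the same label.
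\end{lem}
\begin{proof}
By Proposition \ref{pro:excess}(i), the heights of the horizontal segments across $\hat z$ that meet $\cD$ have measure at most $G_z/u$. The same holds for vertical segments. Each remaining segment has a constant type, and all these types agree because the segments cross. An exceptional point must lie on an exceptional segment of each kind.
\end{proof}

Put $\kappa=\delta^{-2}$. Let $\Xi_1$ be a sum of four independent uniform points of $[-\ell/2,\ell/2]^2$, and let $\Xi_2$ be independent and uniform on $[0,\kappa]^2$. Let $\Xi$ be $\Xi_1+\Xi_2$ rounded to the grid of cells. For a union $A$ of blocks, put $U=A+\Xi$. Let $w$ be $\kappa u$, rounded to a multiple of the cell side. Let $Z$ be the set of points outside $U$ within $\ell^\infty$ distance $w$ of it, and put $U'=\T\setminus(U\cup Z)$. We write $|\partial A|$ for the number of block sides on the boundary of $A$.

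\begin{pro}\label{pro:glue}
Let $\rho,\rho'$ be two densities. Call a boundary side of $A$ \emph{faulty} unless all blocks within distance $6$ of its block in $A$ are clean with label $+$, for both densities. Then there is a function $\varrho\ge0$ on $Z$, depending on $\Xi$, such that
\begin{multline*}
\E_\Xi\Big[\mathcal F(\varrho,Z)+u\iint_{\|x-y\|\le1+2u^{-9}}\varrho(x)\,(\rho\mathbf 1_U+\rho'\mathbf 1_{U'})(y)\Big]\\
\le C\tau\big(\delta^2|\partial A|+\#\{\text{faulty sides}\}\big).
\end{multline*}
The same holds with $-$ in place of $+$.
\end{pro}
\begin{proof}
We begin with the cost of a deformed lattice. Let $B$ be a matrix of rank at most one, with norm at most $C/(\kappa u)$. Around each point of $(I+B)(1+s)\LL^+$, spread unit mass uniformly on $C(h)$, where
\[
h_k=\tfrac12\big((1+s)\ip{(I+B)v_k}{v_k}-1\big)-u^{-9}.
\]
Different hexagons do not interact. The mean of $\ip{Bv_k}{v_k}$ is $\frac12\operatorname{tr}B$, so \eqref{eq:areas} gives $\log(Q(h)/\alpha)=(1+u/2)\operatorname{tr}B+O(\kappa^{-2})$. The cost of one site, together with its share of the area, is therefore
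\begin{equation}\label{eq:elastic}
\log\frac\alpha{Q(h)}-1-\frac u2+pa(1+s)^2(1+\operatorname{tr}B)=O(\kappa^{-2}).
\end{equation}

Along each boundary side, cut $Z$ into rectangles of length $\kappa w$ and height $w$, keeping distance $2w$ from the ends of the side. The leftover area is $O(\kappa w^2)$ per side. We leave it empty, at a cost of $o(\tau)$ per side. Any rectangle can be filled with the lattice for $B=0$, leaving an empty margin of width $3$. This \emph{default filling} costs $O(u\kappa w)$, which accounts for the faulty sides. It remains to achieve an expected cost of $O(uw)$ for a rectangle on a side that is not faulty.

Take coordinates in which the rectangle is $[0,\kappa w]\times[0,w]$, with $U$ below and $U'$ above, and let $e$ be the upward unit vector. First reveal only $\Xi_1$. Surround each of the two long sides by a rectangle with margin $2\kappa$, which will contain that side whatever $\Xi_2$ is. The law of $\Xi_1$ has density at most $\ell^{-2}$. So the excess of $\rho$ near the lower side, and that of $\rho'$ near the upper side, have expected integrals $O(\kappa^3u\,\tau/\ell^2)=O(\kappa^3u^{-1/2})$. By Markov's inequality and Lemma \ref{lem:clean}, with probability at least $1-C\delta^2$ Proposition \ref{pro:excess}(iii) applies at both sides with type $+$. It then provides two translates $\Lambda_0,\Lambda_1$ of $(1+s)\LL^+$. Otherwise we use the default filling.

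Both lattices consist of rows parallel to the long sides, with a common spacing $\varsigma\in[1/2,1]$. Now reveal $\Xi_2$. Let $y_0$ be the distance from the lower side to the nearest row of $\Lambda_0$ below it. Let $y_1$ be the distance from the upper side to the nearest row of $\Lambda_1$ above it. Each is within $O(1/\kappa)$ of uniform on $[0,\varsigma]$ in total variation. If either is within $2/\kappa$ of an endpoint, we use the default filling.

In the remaining case, choose a bounded vector $b$ with $\Lambda_0+b=\Lambda_1-2e/\kappa$. Apply the map
\[
x\mapsto x+e/\kappa+\ip xe\,b/w
\]
to $\Lambda_0$, and place hexagons at the image points in $[3,\kappa w-3]\times[0,w]$. Near the lower side, these points are within $o(1)$ of $\Lambda_0+e/\kappa$. Near the upper side, they are within $o(1)$ of $\Lambda_1-e/\kappa$. Every unit lattice vector $v$ with $\ip ve>0$ has $\ip ve\ge1/2$. So the new hexagons are at $\|\cdot\|$-distance at least $1+1/(3\kappa)$ from those disks of Proposition \ref{pro:excess}(iii) that lie in $U$ or $U'$. The mass outside those disks contributes $o(uw)$ to the double integral.

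By \eqref{eq:elastic}, the $O(\kappa w^2)$ new sites and their shares of area cost $O(uw)$. Counting rows shows that the area of the rectangle exceeds the sum of these shares by $\kappa w(\varsigma-y_0-y_1)+O(w)$. This quantity has expectation $O(w)$, so its expected cost is $O(uw)$. Finally, the default filling is used with probability $O(1/\kappa)$.
\end{proof}

\section{The Contour Argument}\label{sec:contour}

\subsection{Spins and Entropy Inequalities}
We add a spin $\sigma_z\in\{+,-\}$ to each block. Given $\omega$, the spins are independent. If $z$ has a label, then $\sigma_z$ copies it with probability $1-e^{-m\tau}$ and is a fair coin otherwise. If $z$ has no label, $\sigma_z$ is a fair coin. Write this conditional probability as $\frac12e^{-me_z}$. Then $e_z=\tau$ if the spin is opposite to the label, which we call a \emph{mismatch}, and $-1/m\le e_z\le0$ otherwise.

Let $d_z$ be the number of the four neighbors of $z$ with the opposite spin. Let $\sP$ be the product of the Poisson law and fair coins. For $J\ge0$, let $\sS_J$ have density proportional to
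\[
\exp\Big(-\beta|E|-m\sum_z\big(e_z+\tfrac J2d_z\big)\Big)
\]
with respect to $\sP$. Under $\sS_0$, the points have law $\sS$. Each $\sS_J$ is invariant under block translations, and under rotation by $\pi/2$ combined with a flip of all spins.

Regard each spin as located in the lower left cell of its block. For a law $\sQ$ and a union $U$ of cells, let $\sQ_U$ be the marginal on $U$, and define
\[
F_\sQ(U)=\frac{\KL(\sQ_U|\sP_U)-\lambda|U|}m+p|U|+\E_\sQ\Big[\frac\beta{2m}\sum_{x\in\omega\cap U}\deg x+\sum_{z\in U}\big(e_z+\tfrac J2d_z\big)\Big].
\]
Write $F_{\sS_J}(\T)=fL^2$. The Gibbs variational principle reads
\begin{equation}\label{eq:gibbs}
F_\sQ(\T)=fL^2+\KL(\sQ|\sS_J)/m .
\end{equation}
Since $\sP$ is a product over cells, $F_\sQ$ is superadditive over disjoint regions. Moreover, if $U$ is random and contains each cell with the same probability $\pi_0$, then
\begin{equation}\label{eq:shearer}
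\E F_\sQ(U)\le\pi_0F_\sQ(\T).
\end{equation}
For the entropy term this is Shearer's inequality \cite{CGFS,MT}. It follows from the chain rule, because conditioning on fewer cells decreases each conditional relative entropy. The other terms are additive.

Next we compare $F$ with $\cE$:
\begin{equation}\label{eq:cg}
F_\sQ(U)\ge\E_\sQ\Big[\int_U\big(\cE-u^{-5}(1+\rho)\big)+\sum_{z\in U}\big(e_z+\tfrac J2d_z\big)\Big].
\end{equation}
Indeed, the cells are so small that $\deg x\ge mK\rho(x')-1$ for all $x'$ in the cell of $x$. Also, a Poisson variable $X$ of mean $D$ satisfies $\PP[X=k]\le e^{-I(k)}$, where $I(k)=k\log(k/D)-k+D$. Hence $\E e^{I(X)-X/m}\le m+1$. The entropy inequality
\begin{equation}\label{eq:DV}
\E_\sQ\varphi\le\KL(\sQ|\sQ')+\log\E_{\sQ'}e^\varphi
\end{equation}
then gives $\KL(\sQ_U|\sP_U)\ge\sum_{\rm cells}(\E_\sQ[I(X)-X/m]-\log(m+1))$. Since $m\ge u^{30}$, we obtain \eqref{eq:cg}.

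Take the Poisson process of intensity $m\varrho$ from Lemma \ref{lem:trial}, with all spins $+$. By Chebyshev's inequality, each block has label $+$ with probability $1-o(1)$. So \eqref{eq:gibbs} gives
\begin{equation}\label{eq:f}
f\ell^2\le o(\tau),\qquad\text{uniformly in }J .
\end{equation}
Combining \eqref{eq:gibbs}, \eqref{eq:cg} and \eqref{eq:f} with Proposition \ref{pro:excess} for $\chi=1$, we find that every law $\sQ$ satisfies
\begin{equation}\label{eq:mean}
\E_\sQ\Big[\int g+\tau\,\#\{\text{mismatches}\}\Big]\le o(\tau N^2)+C\KL(\sQ|\sS_J)/m .
\end{equation}

\subsection{The Cost of a Family of Contours}
A block $z$ is \emph{good} if it is clean and $\hat z$ has no mismatch. Otherwise it is \emph{bad}. By Lemma \ref{lem:clean}, two neighboring blocks with opposite spins are both bad. We call such a pair a \emph{disagreement}.

Let $\Gamma$ be a set of blocks, and let $\bar\sigma$ assign a sign to each nearest-neighbor component of its complement. Let $\mathcal C(\Gamma,\bar\sigma,k)$ be the event that all blocks of $\Gamma$ are bad, that $\Gamma$ contains exactly $k$ disagreements, and that every other block $z$ within distance $20$ of $\Gamma$ is good and has $\sigma_z=\bar\sigma_z$. Let $q(J)$ be the expected fraction of blocks that carry the minority spin under $\sS_J$.

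\begin{pro}\label{pro:peierls}
Let $\delta$ be sufficiently small and $u$ sufficiently large. If
\begin{equation}\label{eq:pure}
(\tau+J)\,q(J)\le\delta^2\tau,
\end{equation}
then $\sS_J[\mathcal C(\Gamma,\bar\sigma,k)]\le4\exp\big(-m(c\delta\tau|\Gamma|+Jk)\big)$ for all $\Gamma,\bar\sigma,k$.
\end{pro}
\begin{proof}
Let $\sQ$ be $\sS_J$ conditioned on $\mathcal C=\mathcal C(\Gamma,\bar\sigma,k)$. Let $A^0$ consist of the blocks within distance $10$ of $\Gamma$, and split the other blocks into $A^+$ and $A^-$ according to $\bar\sigma$. We have $|\partial A^\pm|\le C|\Gamma|$. Under $\sQ$, all blocks within distance $6$ of a boundary block of $A^\pm$ are good, with spin and label $\pm$. Let $U^0,U^+,U^-$ be the translates of the three sets by $\Xi$. By \eqref{eq:gibbs} and superadditivity,
\begin{equation}\label{eq:split}
fL^2-\frac1m\log\sS_J[\mathcal C]\ge\E_\Xi\big[F_\sQ(U^0)+F_\sQ(U^+)+F_\sQ(U^-)\big].
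\end{equation}

\emph{The contours.} Let $\chi$ be the convolution of $\mathbf 1_{A^0}$ with the law of $\Xi_1+\Xi_2$. It satisfies the hypothesis of Proposition \ref{pro:excess}(ii), and it equals $1$ on $\hat z$ for each $z\in\Gamma$. The set $\Omega$ is covered by $O(|\Gamma|)$ clean blocks. The probability that $x\in U^0$ differs from $\chi(x)$ by at most $u^{-10}\mathbf 1_\Omega(x)$. Every $z\in\Gamma$ has $G_z>\delta\tau$ or a mismatch in $\hat z$. So \eqref{eq:cg} and parts (i) and (ii) of Proposition \ref{pro:excess} give
\begin{equation}\label{eq:U0}
\E_\Xi F_\sQ(U^0)\ge(c\delta-o(1))\tau|\Gamma|+Jk .
\end{equation}

\emph{The two phases.} Let $\sM$ be $\sS_J$ conditioned on at least half of the spins being $+$. By symmetry this event has probability at least $1/2$, so $F_\sM(\T)\le fL^2+(\log2)/m$. The law $\sM$ is invariant under block translations. By translating a sample together with its excess function by a uniformly random block, we may assume that the pair is invariant too. Under $\sM$, a given spin is then $-$ with probability at most $2q(J)$. By \eqref{eq:mean}, a given block is bad with probability $o(1)$.

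Let $Z$ and $U'$ be the regions associated with $U^+$ in Proposition \ref{pro:glue}. Given $\Xi$, we build a new configuration from independent samples of $\sQ$ and $\sM$. Keep the first sample on $U^+$ and the second on $U'$. On $Z$, set all spins to $+$ and place a Poisson process of intensity $m\varrho$, with $\varrho$ from Proposition \ref{pro:glue}. Call the resulting law $\sQ'$.

By the chain rule and convexity, $\KL(\sQ'|\sP)$ is at most the sum of the relative entropies of $\sQ_{U^+}$ and $\sM_{U'}$, plus the expected relative entropy of the filling. There are no edges between $U^+$ and $U'$. So the points contribute to $F_{\sQ'}(\T)-F_\sQ(U^+)-F_\sM(U')$ at most the mean of the quantity estimated in Proposition \ref{pro:glue}. Each side is faulty with probability at most $Cq(J)+o(1)$.

The spin terms change only near $\partial A^+$. A block that is good with spin $+$ in both samples keeps its spin and its label, because types are determined locally and $Z$ is thin. So the spins contribute at most $C((\tau+J)q(J)+o(\tau))|\partial A^+|$ in expectation. By \eqref{eq:pure} and \eqref{eq:gibbs},
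\[
fL^2\le\E_\Xi F_{\sQ'}(\T)\le\E_\Xi\big[F_\sQ(U^+)+F_\sM(U')\big]+C\delta^2\tau|\Gamma| .
\]
The shift $\Xi$ is uniform modulo block translations. Hence \eqref{eq:shearer} gives $\E_\Xi F_\sM(U')\le f|U'|+(\log2)/m$, and therefore
\begin{equation}\label{eq:share}
\E_\Xi F_\sQ(U^+)\ge f\,|U^+\cup Z|-(\log2)/m-C\delta^2\tau|\Gamma| .
\end{equation}
The same holds for $U^-$.

Insert \eqref{eq:U0} and the two bounds \eqref{eq:share} into \eqref{eq:split}. The area not covered by $U^+$, $U^-$ and their two strips is at most $C\ell^2|\Gamma|$. By \eqref{eq:f}, we obtain
\[
-\frac1m\log\sS_J[\mathcal C]\ge\big(c\delta-C\delta^2-o(1)\big)\tau|\Gamma|+Jk-\frac{\log4}m .
\]
Taking $\delta$ small completes the proof.
\end{proof}

\subsection{Long-Range Order}
We now fix $\delta$ and let constants depend on it.

\begin{lem}\label{lem:twopoint}
Suppose that \eqref{eq:pure} holds. Then for every law $\sQ$ and every nonzero block displacement $y$,
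\[
\frac1{N^2}\E_\sQ\#\{z:\sigma_z\ne\sigma_{z+y}\}\le\frac C{m(\tau+J)}\Big(1+\frac{|y|\,\KL(\sQ|\sS_J)}{N^2}\Big).
\]
\end{lem}
\begin{proof}
Join two bad blocks if they are within distance $20$, and call the resulting components \emph{contours}. The \emph{size} of a contour is the side of the smallest square of blocks that contains it. For $1\le j\le N/10$, let $\Gamma_j$ be the union of the contours of size at least $j$, and let $k_j$ be the number of disagreements in it.

Let $\gamma$ be a contour of size less than $j$. An even number of its disagreements surround each corner of the block grid. So they form the boundary of a set $\operatorname{int}\gamma$, contained in the smallest square around $\gamma$. The number of blocks in $\operatorname{int}\gamma$ is at most the size of $\gamma$ times its number of disagreements. Flip the spins in $\operatorname{int}\gamma$ for each such $\gamma$ in turn. The result $\bar\sigma$ has disagreements only in $\Gamma_j$, and it differs from $\sigma$ in at most $\sum_{i\le j}k_i$ blocks.

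The $20$-neighborhood of a contour of size at least $j$ is connected, avoids $\gamma$, and is not contained in the square around $\gamma$. So it avoids $\operatorname{int}\gamma$. It follows that $\mathcal C(\Gamma_j,\bar\sigma,k_j)$ occurs.

Given $\Gamma$, there are at most $C^{|\Gamma|}$ choices of $\bar\sigma$ and $k$. There are at most $N^2C^i$ possible contours with $i$ blocks, and a contour of size at least $j$ has $i\ge j/20$. By Proposition \ref{pro:peierls},
\[
\E_{\sS_J}\exp\Big(\frac m2\big(c\delta\tau|\Gamma_j|+Jk_j\big)\Big)\le4\exp\Big(N^2\sum_{i\ge j/20}C^ie^{-mc\delta\tau i/2}\Big)\le4\exp(N^2e^{-j}).
\]
Since $k_j\le2|\Gamma_j|$, inequality \eqref{eq:DV} gives
\[
\E_\sQ k_j\le\frac C{m(\tau+J)}\big(1+\KL(\sQ|\sS_J)+N^2e^{-j}\big).
\]
Now take $j=\lfloor\min\{|y|,N/10\}\rfloor$, where we may assume $|y|\le N$. The number of $z$ with $\bar\sigma_z\ne\bar\sigma_{z+y}$ is at most $2|y|k_j\le C\sum_{i\le j}k_i$. The same bound, with a larger constant, therefore holds for $\sigma$. Summing the previous estimate over $i\le j$ proves the lemma.
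\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Apply Lemma \ref{lem:twopoint} with $\sQ=\sS_J$ and average over $y$. This shows that \eqref{eq:pure} implies $(\tau+J)q(J)\le C/m\le\delta^2\tau/2$. So the function $J\mapsto(\tau+J)q(J)$ takes no value in $(\delta^2\tau/2,\delta^2\tau]$. On a fixed torus this function is continuous, and it tends to $0$ as $J\to\infty$ because $q(J)$ decays exponentially. Hence \eqref{eq:pure} holds for all $J$, and in particular for $J=0$.

Extend the given law $\sQ$ by sampling the spins as under $\sS_0$. This does not change the relative entropy. By translation invariance, we may shift $x$ and $y$ by a common uniform vector. By \eqref{eq:mean}, the mean value of $g$ is $o(u^{-3/2})$, and the mean fraction of mismatches is $o(1)$.

By Markov's inequality, Proposition \ref{pro:excess}(iii) applies with probability $1-o(1)$ to the squares of side $4/\eps$ centered at $x$ and at $y$. Both locations are then crystalline, each with its own type. By Lemma \ref{lem:clean}, these types equal the spins of their blocks with probability $1-o(1)$. By Lemma \ref{lem:twopoint}, the two spins differ with probability at most $o(1)+C|x-y|\mathcal K/L^2$. This proves the first claim.

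For the second, take $\sQ=\sS$ and divide $\T$ into squares of side about $R'$, a large constant. In a square where Proposition \ref{pro:excess}(iii) applies, the sum of the degrees is $(1+O(1/R')+o(1))m^2/a$ times the area. The other squares cover an expected fraction $o(1)$ of $\T$. By Proposition \ref{pro:excess}(i) and \eqref{eq:mean}, the expected sum of the degrees in them is $o(m^2L^2)$. Since $R'$ is arbitrary, the claim follows.
\end{proof}

\section{Moving from the Strauss Process to the Conditioned Graph}\label{sec:transfer}

We need an equivalence of ensembles with an error of surface order. In this section $\sP$ is the Poisson law, without spins.

\begin{lem}\label{lem:ensembles}
Suppose that $\sS[|E|\le T]=1/2$, and let $\sQ$ be $\sP$ conditioned on $\{|E|\le T\}$. Then $\KL(\sQ|\sS)\le C\beta\lambda^2L$.
\end{lem}
\begin{proof}
Divide $\T$ into $k\times k$ squares, where $k=\lfloor L/2\rfloor$. Call a configuration \emph{tame} if, in each column, the squares of the numbers of points add up to at most $C\lambda^2L$. For large $C$, Chebyshev's inequality and a union bound show that this has $\sP$-probability at least $3/4$. Tameness and $e^{-\beta|E|}$ are both decreasing. So the same bound holds under $\sS$, by the Harris--FKG inequality \cite{LastPenrose}.

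Let $\omega,\omega'$ be independent samples of $\sS$. With probability at least $1/16$, both are tame and $|E(\omega)|\le T<|E(\omega')|$. Exchange their first $j$ columns to get $\omega_j,\omega_j'$. Put $T'=C'\lambda^2L$ for a large constant $C'$. By tameness, the exchange alters the total edge count of the pair by at most $T'$, and $|E(\omega_j)|$ moves by at most $T'$ when $j$ increases by one. So $T-T'\le|E(\omega_j)|\le T$ for some $j$. Each exchange preserves $\sP\otimes\sP$, and hence
\[
\tfrac1{16}\le(k+1)e^{\beta T'}\,\sS\big[T-T'\le|E|\le T\big]\le(k+1)\,e^{2\beta T'-\beta T}\,\frac{\sP[|E|\le T]}{\E_\sP e^{-\beta|E|}} .
\]
It follows that $d\sQ/d\sS\le16(k+1)e^{2\beta T'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a given $u$, rescale the torus so that $L=(1+u^{-9})/r$ and $\lambda=n/L^2$. Then $m=\lambda\alpha e^{-u}$ and $\beta=u/m$ are continuous functions of $u$. Let $u_*$ solve $\alpha e^{-u}=\sqrt{a\nu t}$, so that $u_*\sim\frac12\log(1/t)$ as $t\to0$. As $u$ runs over $[u_*-1,u_*+1]$, the ratio $m/m_*$ runs from $e+o(1)$ to $1/e+o(1)$. Throughout this interval $m\ge u^{30}$, and $L\ge u^4$ if $\theta$ is small.

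We have $t\mu=m_*^2/(2ar^2)$. By the last claim of Theorem \ref{thm:order} and continuity, some $u$ in the interval has $\sS[|E|\le t\mu]=1/2$, and for this $u$ we have $m=(1+o(1))m_*$. By Lemma \ref{lem:ensembles}, the conditioned law has $\mathcal K\le Cu(\lambda/m)^2L\le C_tL$, where $C_t$ depends only on $t$ and the norm. For small $\theta$ this is at most $u^{-6}L^2$. Theorem \ref{thm:order}, applied with $\eps/10$, bounds the required probability from below by $1-o(1)-CC_t\theta$. Choose $t$ small, and then $\theta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strauss}]
Define $u$ by $\beta\lambda=(1+u^{-9})^2ue^u/\alpha$, and dilate the plane by $1+u^{-9}$. The lower bound on $\lambda$ makes $u$ large. The upper bound gives $u\le\beta^{-1/30}$, so $m=u/\beta\ge u^{30}$. Thus we are in the setting of Section \ref{sec:model}.

Let $L\to\infty$. On each bounded region, the laws $\sS$ have uniformly bounded densities with respect to the Poisson law. So a subsequence converges on all bounded local functions, and the limit is a translation-invariant Gibbs measure \cite{Dereudre}. By Theorem \ref{thm:order} with $\sQ=\sS$, any two locations are $(1/100,m,1)$-crystalline of the same type with limiting probability at least $0.9$.

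The ergodic components of the limit are again Gibbs measures. Let $\pi_\pm$ be the probability, in a component, that the origin is crystalline of type $\pm$. The ergodic theorem gives $\E[\pi_+^2+\pi_-^2]\ge0.9$. Since $\pi_++\pi_-\le1$, some component has $\max\{\pi_+,\pi_-\}\ge0.9$. Rotation by $\pi/2$ exchanges $\pi_+$ and $\pi_-$, so it maps this component to a different Gibbs measure.
\end{proof}

\section{Proof of the Lower Tail Asymptotics}\label{sec:rate}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Here $o(1)$ refers to the limit in the theorem. Put $k_*=2^d\Delta/(\nu r^d)$ and $n_*=k_*m_*=n\sqrt{2^d\Delta t}$, so that $t\mu=k_*m_*^2/2$. The largest size of a subset of the torus with distances above $r$ is $k=(1+o(1))k_*$.

Fix a small $\gamma>0$. Choose between $(1-C\gamma)k_*$ and $k_*$ balls of radius $\gamma r$, with centers more than $(1+2\gamma)r$ apart. If each ball contains exactly $\lfloor m_*\rfloor$ points and there are no other points, then $|E|\le t\mu$. Computing the probability of this event and letting $\gamma\to0$ gives
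\begin{equation}\label{eq:lower}
\log\PP[|E|\le t\mu]\ge-n+(\tfrac12-o(1))\,n_*\log(1/t).
\end{equation}

For the converse we use the greedy proof of Tur\'an's theorem, as in F\"uredi's stability argument \cite{Furedi}. Repeatedly choose a vertex of minimum degree in the remaining graph, and remove it together with its neighbors. The chosen vertices form an independent set. So this splits $\omega$ into at most $k$ parts, whose sizes we denote by $n_1,\dots,n_k$, allowing zeros.

Let $X$ count the edges between different parts, and let $X'$ count the non-edges inside parts. When the $i$th part is removed, all its vertices have degree at least $n_i-1$. Hence $X\ge2X'$, and
\begin{equation}\label{eq:turan}
|E|=\sum_i\binom{n_i}2+X-X'\ge\sum_i\binom{n_i}2+\frac{X+X'}3 .
\end{equation}
By convexity, $|E|\le t\mu$ therefore forces $|\omega|\le(1+o(1))n_*$. For fixed $y>0$, the Chernoff bound gives
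\[
\log\PP[|\omega|\le yn_*]\le-n+(\tfrac y2+o(1))\,n_*\log(1/t).
\]
Together with \eqref{eq:lower}, this proves the asymptotic formula. It also shows that $|\omega|=(1+o(1))n_*$ with conditional probability tending to one.

On that event, \eqref{eq:turan} gives $X+X'=o(t\mu)$ and $\sum_i(n_i-m_*)^2=o(km_*^2)$. So there are $(1-o(1))k$ nonempty parts, almost all of size $(1+o(1))m_*$, and changing $X+X'$ edges makes them disjoint cliques. The chosen vertices give the required packing.
\end{proof}

\end{document}
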